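\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Up}{\Upsilon}
\newcommand{\nd}{\nabla}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
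\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}

\title[Sub-Riemannian powers of the Laplacian]
{Conformally invariant powers of the sub-Laplacian on sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conformally invariant powers of the sub-Laplacian are constructed on all
equiregular sub-Riemannian manifolds. The step is arbitrary and the tangent
group may vary from point to point. The powers obtained are those in the
theorem of Graham, Jenne, Mason and Sparling, with the dimension replaced by
the Hausdorff dimension; for most growth vectors every power is obtained. The
first power defines a scalar curvature and a Yamabe problem, for which Aubin's
existence criterion is shown to hold.
\end{abstract}

\maketitle

\section{Introduction}

The conformal Laplacian and its higher order relatives are among the main
tools of conformal geometry. By \cite{GJMS}, on Riemannian $n$-manifolds the
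operator $\Delta^k$ can be made conformally invariant by adding natural lower
order terms, provided that $k\le n/2$ when $n$ is even. Analogues are known for
a few special sub-Riemannian geometries. In CR geometry the second order
operator is due to Jerison and Lee \cite{JL}, and the higher powers to Gover and
Graham \cite{GG}. These were extended to partially integrable structures by
Tanno \cite{Ta} and Matsumoto \cite{Ma}. A second order operator is available in
quaternionic contact geometry \cite{Bi}, and Afeltra \cite{Af} has recently
introduced a scalar curvature and a Yamabe problem for manifolds modelled on a
group of Heisenberg type. In all of these geometries the tangent group is one
fixed group, of step at most two and of a very special kind. On a general
sub-Riemannian manifold the tangent group has arbitrary step and varies with the
point, and there, to our knowledge, even the existence of a conformal
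sub-Laplacian has been open. In this paper we extend the theorem of \cite{GJMS},
in its full range, to this setting.

Let $(M,H,g)$ be an equiregular sub-Riemannian manifold of dimension at least
three. We call the list $(d_1,\dots,d_\kappa)$ of dimensions of the layers of its
tangent groups its {\em type}. Its Hausdorff dimension is $Q=\sum jd_j$. Denote
by $\Delta_g$ the nonnegative sub-Laplacian for Popp's measure, and by $\E(w)$
the conformal densities of weight $w$. These notions are recalled in the next
section. Our main result is the following.

\begin{theorem}\label{main}
Let $k\in\N$, and if $Q$ is even suppose that $k\le Q/2$. On equiregular
sub-Riemannian manifolds of any given type there is a natural, formally
self-adjoint, conformally invariant differential operator
$$
P_{2k}:\E(k-Q/2)\to\E(-k-Q/2)
$$
with real coefficients, whose principal symbol is that of $\Delta_g^k$.
\end{theorem}
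\noindent
Explicitly, if $\hat g=e^{2\Up}g$ then
$P^{\hat g}_{2k}=e^{-(Q/2+k)\Up}\circ P^g_{2k}\circ e^{(Q/2-k)\Up}$.
As in \cite{GG}, the principal symbol is meant in the ordinary isotropic sense.

The restriction on $k$ cannot be dropped from a statement covering all types,
since it is necessary for Riemannian manifolds \cite{GH}. For most types,
however, much more is true. Call $x\in M$ an {\em Iwasawa point} if the tangent
group at $x$ is Euclidean space, or a complex, quaternionic or octonionic
Heisenberg group with its standard metric. The Iwasawa points form a closed set,
which is empty unless the type is $(n)$, $(2n,1)$, $(4n,3)$ or $(8,7)$.

\begin{theorem}\label{generic}
On the complement of the Iwasawa points there is, for every $k\in\N$ and every
$w\in\R$, a natural conformally invariant differential operator
$\E(w)\to\E(w-2k)$ whose principal symbol is that of $\Delta_g^k$.
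\end{theorem}

Theorem~\ref{generic} comes from a conformally invariant connection on densities,
whose existence we deduce from the Liouville theorem of Cowling and Ottazzi
\cite{CO}. The normalization is in the spirit of the canonical connections
of \cite{Mo} and \cite{GS} for a fixed tangent group. No such connection exists on
the standard Heisenberg groups, and the main work in Theorem~\ref{main} is to find
operators which are smooth across the set where the tangent group becomes of
Iwasawa type. This set cannot be avoided by perturbation. For example, every
metric on a contact distribution of $S^5$ has Iwasawa points. Otherwise the
eigenspaces of the Levi bracket would split $H$ into two plane bundles, and
$S^5$ would be parallelizable.

Near the Iwasawa points we obtain the operators as obstructions to solving an
eigenvalue equation for a formal metric in one higher dimension, as in
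\cite{GZ}, \cite[\S5]{GG} and \cite{Ma}. At each boundary point our metric is
asymptotic to a solvable group which depends on the point. Einstein metrics with
this behaviour were constructed by Armstrong and Biquard \cite{AB} for
distributions close to the quaternionic and octonionic ones. There the Einstein
condition selects the conformal class on the distribution. Since our conformal
class is arbitrary, the Einstein equation in general fails already at leading
order. We therefore add a source term, and propagate it off the boundary by an
auxiliary equation built from a characteristic polynomial. The point is to choose
this equation so that it has no indicial roots at the orders which matter.

For $k=1$, self-adjointness forces $P_2=\Delta_g+S_g$ for a natural function
$S_g$, which plays the role of the scalar curvature. Put $2^*=2Q/(Q-2)$, and for
$M$ closed let
$$
Y(M)=\inf_{u\neq0}\ \|u\|_{2^*}^{-2}\int_M uP_2u\,d\mu_g .
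$$
This is a conformal invariant. Let $Y_x>0$ be the Sobolev constant of the tangent
group at $x$, that is, the same infimum for its sub-Laplacian and Popp measure,
taken over compactly supported functions. Aubin's criterion \cite{Au} takes the
following form.

\begin{theorem}\label{yamabe}
Let $M$ be closed and connected. Then $Y(M)\le Y_x$ for all $x\in M$. If the
inequality is strict for all $x$, in particular if $Y(M)\le0$, then the infimum is
attained by a smooth positive function, and the conformal class contains a metric
with $S_g$ constant.
\end{theorem}
\noindent
Some hypothesis is needed, since the infimum is not attained on certain CR
three-spheres \cite{CMY}. We do not treat the case of equality. Nor do we claim
that the operators $P_{2k}$ are unique: the construction involves universal
choices, which are made once for each type.

Section~\ref{geom} collects the facts that we need about sub-Riemannian manifolds.
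Theorem~\ref{generic} is proved in Section~\ref{weyl}. The formal metric is
constructed in Section~\ref{poincare}. In Section~\ref{ops} we use it to prove
Theorem~\ref{main}, and we end with the proof of Theorem~\ref{yamabe}.

\section{Sub-Riemannian Geometry}\label{geom}

A {\em sub-Riemannian structure} on a smooth manifold $M$ is a subbundle
$H\subset TM$ with a positive definite metric $g$. Set $H^0=0$, $H^1=H$ and
$H^{j+1}=H^j+[H,H^j]$. The structure is {\em equiregular} if each $H^j$ is a
subbundle and $H^\kappa=TM$ for some $\kappa$. We always assume this, and that
$\dim M\ge3$. The bracket of vector fields makes
$$
\fn=\fn_1\oplus\dots\oplus\fn_\kappa,\qquad \fn_j=H^j/H^{j-1},
$$
a bundle of graded nilpotent Lie algebras, whose fibers need not be isomorphic to
one another. We put $d_j=\operatorname{rank}\fn_j$. The {\em tangent group} $N_x$
is the simply connected group of $\fn_x$, with the left-invariant sub-Riemannian
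structure defined by $g_x$. We identify $N_x$ with $\fn_x$ by the exponential map.

Iterated brackets give surjections $H^{\otimes j}\to\fn_j$, and hence inner
products on the $\fn_j$. Since $\fn$ and $TM$ have the same determinant bundle,
these define a smooth measure $\mu_g$, called {\em Popp's measure} (see
\cite{BR}). The sub-Laplacian is defined by
$$
\int v\,\Delta_gu\,d\mu_g=\int\langle d_Hu,d_Hv\rangle\,d\mu_g,
\qquad v\in C^\infty_c(M),
$$
where $d_Hu=du|_H$. Under a conformal change $\hat g=e^{2\Up}g$ the inner product
on $\fn_j$ is multiplied by $e^{2j\Up}$, so $\mu_{\hat g}=e^{Q\Up}\mu_g$.

A {\em density} $u\in\E(w)$ is given by a function for each metric in the conformal
class, subject to $\hat u=e^{w\Up}u$. Compactly supported elements of $\E(-Q)$
have an invariant integral. Hence the formal adjoint of a conformally invariant
operator $\E(k-Q/2)\to\E(-k-Q/2)$ is again such an operator. An operator is
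{\em natural} if its coefficients are smooth functions of a finite jet of $(H,g)$
and its formation commutes with local diffeomorphisms. Each construction below
consists of finitely many differentiations and smooth pointwise operations. So
naturality follows once the result is known to be independent of the local choices
made.

We next describe the Iwasawa groups. Let $\K$ be $\R$, $\mathbb C$, $\mathbb H$ or
$\mathbb O$, and let $m=\dim_\R\K$. Let $\fv=\K^n$, where $n=1$ if $\K=\mathbb O$,
and put $d=\dim_\R\fv$. Let $J_0=I$, and let $J_1,\dots,J_{m-1}$ be left
multiplication by the imaginary units. Then
\begin{equation}\label{cliff}
J_\alpha J_\beta^T+J_\beta J_\alpha^T=J_\alpha^TJ_\beta+J_\beta^TJ_\alpha
=2\delta_{\alpha\beta}I,\qquad 0\le\alpha,\beta\le m-1 .
\end{equation}
Let $\fz$ have orthonormal basis $Z_1,\dots,Z_{m-1}$. Make $\fv\oplus\fz$ a Lie
algebra, with $\fz$ central, by means of the bracket
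\begin{equation}\label{b0}
b_0(X,X')=2\sum_{\alpha\ge1}\langle J_\alpha X,X'\rangle Z_\alpha .
\end{equation}
Then $x$ is an Iwasawa point if there is a graded isomorphism of $\fn_x$ onto one
of these algebras which is an isometry on the first layer.

\begin{proposition}[{\cite[Theorem 3.2]{CO}}]\label{liouville}
If $x$ is not an Iwasawa point, then every conformal vector field on $N_x$ is the
sum of a right-invariant field and a field generating graded automorphisms.
\end{proposition}
\noindent
The alternative in the cited theorem is that the conformal vector fields form a
simple graded Lie algebra of real rank one with negative part $\fn_x$. In that case
$\fn_x$ is one of the algebras \eqref{b0}. The part of degree zero acts conformally
and irreducibly on the first layer, so the metric is a multiple of the standard
one. A dilation removes the multiple, and so $x$ is an Iwasawa point.

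We shall need the first term in the deviation of $M$ from $N_x$. Grade the
polynomials on $\fn_x$ by giving degree $j$ to the linear functions on the $j$-th
layer. Let $\cX_j$ be the space of polynomial vector fields which raise degrees by
$j$. The left-invariant field $\tilde v$ of a vector $v\in H_x$ lies in $\cX_{-1}$.
Fix an orthonormal basis $v_i$ of $H_x$. By a {\em chart} at $x$ we mean a germ of a
diffeomorphism $\phi:(\fn_x,0)\to(M,x)$, together with a local orthonormal frame
$X_i$ of $H$ with $X_i(x)=v_i$, such that as Taylor series
\begin{equation}\label{chart}
\phi^*X_i=\tilde v_i+U_i+(\text{terms of degree}\ge1),\qquad U_i\in\cX_0 .
\end{equation}
We regard $U=(U_i)$ as an element of $H_x^*\otimes\cX_0$. The first assertion below
is standard (compare \cite{RS}).

\begin{lemma}\label{charts}
Charts exist, and locally they can be chosen to depend smoothly on $x$. A change of
chart at $x$ replaces $U_i$ by
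$$
U_i+[Z,\tilde v_i]+\sum_j\theta_{ij}\tilde v_j ,
$$
where $Z\in\cX_1$ and $(\theta_{ij})$ is a skew matrix of homogeneous polynomials of
degree one.
\end{lemma}
\begin{proof}
Complete the $X_i$ to a frame $X_a$ adapted to the filtration, with $X_a$ a section
of $H^{w_a}$. Write $[X_b,X_c]=\sum c^a_{bc}X_a$, so that $c^a_{bc}=0$ if
$w_a>w_b+w_c$. Let $\phi(y)=\exp(\sum y^aX_a)x$, and let $\omega^a$ be the pullback
of the dual coframe. For $\rho=\sum y^a\partial_a$ we have $\omega^a(\rho)=y^a$, and
therefore
$$
\Lie_\rho\omega^a=dy^a-\sum (c^a_{bc}\circ\phi)\,y^b\omega^c .
$$
This determines the Taylor series of $\omega^a$ recursively. It shows that
$\omega^a$ has no terms of degree less than $w_a$, and that the terms of degree $w_a$
satisfy the same equation with the structure constants of $\fn_x$. Those terms are
thus the left-invariant forms of $N_x$, and \eqref{chart} follows by duality.

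Now take any chart, and a function $u$ near $x$. By \eqref{chart}, the lowest degree
occurring in $u\circ\phi$ is the least $j$ for which some number
$X_{i_1}\cdots X_{i_j}u(x)$ is nonzero. These numbers are obtained by applying
$\tilde v_{i_1}\cdots\tilde v_{i_j}$ to the leading part of $u\circ\phi$, and they
determine that part. They are the same for all frames with $X_i(x)=v_i$, since a
change of frame only adds shorter words. So the leading part of $u\circ\phi$ is
independent of the chart. Applying this to the coordinate functions, we see that the
transition map between two charts acts on functions as $1+Z+\cdots$ with
$Z\in\cX_1$. The orthogonal matrix relating the two frames is $I+\theta+\cdots$ with
$\theta$ skew. The formula follows by collecting the terms of degree zero.
\end{proof}

\section{Invariant Operators Via a Weyl Connection}\label{weyl}

In this section we work on the open set of points which are not Iwasawa points. There
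the conformal class determines a horizontal connection on densities, by the following
result.

\begin{proposition}\label{weylform}
There is a natural section $\alpha_g$ of $H^*$ such that
$\alpha_{\hat g}=\alpha_g+d_H\Up$ whenever $\hat g=e^{2\Up}g$.
\end{proposition}

\noindent
{\em Proof of Theorem~\ref{generic} using Proposition~\ref{weylform}.}
For $u\in\E(w)$ put $D_wu=d_Hu-wu\alpha_g$. Under a conformal change $D_wu$ is
multiplied by $e^{w\Up}$. Define $\Box_w$ by
$$
\int v\,\Box_wu\,d\mu_g=\int\langle D_wu,D_{2-Q-w}v\rangle\,d\mu_g
$$
for all compactly supported $v\in\E(2-Q-w)$. The right hand side is conformally
invariant. Hence $\Box_w:\E(w)\to\E(w-2)$ is conformally invariant, and it has the
principal symbol of $\Delta_g$. The required operator is
$\Box_{w-2k+2}\cdots\Box_{w-2}\Box_w$.
\qed

\medskip
\noindent
{\em Proof of Proposition~\ref{weylform}.}
Regard $\xi\in H_x^*$ as a polynomial of degree one. With $Z$ and $\theta$ as in
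Lemma~\ref{charts}, define a linear map into $H_x^*\otimes\cX_0$ by
$$
\partial(Z,\theta,\xi)_i=[Z,\tilde v_i]+\sum_j\theta_{ij}\tilde v_j-\xi\tilde v_i .
$$
If this vanishes, then $Z$ is a conformal vector field on $N_x$ of degree one. The
fields in Proposition~\ref{liouville} have only components of degree at most zero, so
$Z=0$. Then $\theta=\xi I$, and both sides vanish because $\theta$ is skew. Thus
$\partial$ is an injective bundle map.

The inner products on the layers induce one on $H^*\otimes\cX_0$. Let $\partial^+$ be
the left inverse of $\partial$ which vanishes on the orthogonal complement of the
image. It is smooth. It depends only on the conformal class, because a conformal
change multiplies this inner product by the scalar $e^{-2\Up}$. Define $\alpha_g(x)$
to be the $\xi$-component of $\partial^+U$. By Lemma~\ref{charts} this is independent
of the chart and smooth in $x$. It does not depend on the basis $v_i$ either.

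A constant rescaling of $g$ does not change $U$ as a tensor, so in checking the
transformation law at $x$ we may assume $\Up(x)=0$. Then $(\phi,e^{-\Up}X_i)$ is a
chart for $\hat g$. The part of degree one of $\Up\circ\phi$ is $\xi=d_H\Up(x)$.
Therefore $\hat U=U+\partial(0,0,\xi)$, as required.
\qed

\section{Poincar\'e Metrics}\label{poincare}

In this section we fix one of the algebras \eqref{b0} with $m\ge2$ and $d\ge4$, and
consider manifolds of type $(d,m-1)$. Thus $d\ge m$ and $Q=d+2m-2$. We construct a
substitute for the Poincar\'e metric of \cite{FG} near the Iwasawa points.

Rescale the inner product on $\fn_2$ by the universal constant which makes the
$Z_\alpha$ orthonormal in the model. Orthonormal bases of the two layers then identify
the bracket of $\fn_x$ with an element $b(x)$ of
$\cB=\operatorname{Hom}(\Lambda^2\fv,\fz)$. It is defined up to the action of
$\Gamma=O(\fv)\times O(\fz)$, and its orbit is conformally invariant. The point $x$ is
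an Iwasawa point exactly when $b(x)$ lies in the compact orbit $\cO=\Gamma b_0$.

Put $\fk=\R Z_0\oplus\fz$ and $\fs=\fv\oplus\fk$. Let $G_0$ be the inner product on
$\fs$ for which these sums are orthogonal and $|Z_0|=1$. Each $b\in\cB$ extends to a Lie
bracket on $\fs$ by
$$
[Z_0,X]=X\quad(X\in\fv),\qquad [Z_0,Z]=2Z\quad(Z\in\fz).
$$
Let $S_b$ be the corresponding simply connected group. It is well known that
$(S_{b_0},G_0)$ is the hyperbolic space over $\K$, with curvature between $-4$ and $-1$
(see \cite{BTV}). It satisfies $\Ric=-\lambda G_0$, where $\lambda=d+4m-4$.

We work with formal power series on $M\times[0,\infty)$ in the second variable $r$. A
conformal change is accompanied by the change of variable $\hat r=e^\Up r$. Let $X_i$ be
a local orthonormal frame of $H$, and let $T_\alpha$, $\alpha\geq 1$, be vector fields
projecting to an orthonormal frame of $\fn_2$. As in \cite{EMM}, we replace the tangent
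bundle by the module $\cV$ spanned over $C^\infty(M)[[r]]$ by
$$
e_0=r\partial_r,\qquad e_i=rX_i,\qquad e_\alpha=r^2T_\alpha .
$$
Under a conformal change these fields become
$$
e_0,\qquad e_i-r(X_i\Up)e_0,\qquad e_\alpha-r^2(T_\alpha\Up)e_0 .
$$
Adding a horizontal field to $T_\alpha$ changes $e_\alpha$ by an element of $r\cV$. Hence
$\cV$ depends only on the conformal class. So does the identification, up to $\Gamma$, of
its fiber at $(x,0)$ with $\fs$. The module $\cV$ is closed under brackets, and at $(x,0)$
the structure functions of the frame $e_a$ are the structure constants of $S_{b(x)}$.

All tensors below are tensors on $\cV$, and $O(r^s)$ refers to their components in the
frame $e_a$. A metric $G$ on $\cV$ has a Levi-Civita connection $\nd$ and a curvature
tensor $R$, given by the usual formulae. We write $\Delta_G$ for its nonnegative Laplacian,
$\delta^*W=\frac12\Lie_WG$ for $W\in\cV$, and $\mathring R$ for the action of the curvature
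on symmetric 2-tensors, normalized by $\mathring RG=\Ric$.

If $\zeta\in\cV$ and $s\ge1$, then $\Lie_{r^s\zeta}$ raises the order in $r$ by at least
$s$. Its exponential is therefore defined, and is a formal diffeomorphism preserving $\cV$.
We call a finite composition of such exponentials an {\em admissible map}. Admissible maps
preserve the leading coefficient of every function and every tensor.

Consider the following operator on symmetric 2-tensors:
\begin{equation}\label{L}
\cL=\nd^*\nd+\tfrac23\cK-4m,\qquad\text{where }\cK=4-\mathring R .
\end{equation}
Let $q$ be the dimension of its kernel on the left-invariant tensors of $(S_{b_0},G_0)$. Our
unknown is a list $u=(G,W,E,\Lambda,a)$, consisting of a metric, a vector field, a symmetric
2-tensor, and functions $\Lambda$ and $a=(a_1,\dots,a_q)$. The equations are
\begin{equation}\label{system}
\begin{gathered}
\Ric(G)+\Lambda G-\delta^*W-E=0,\\
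\cL^qE+a_1\cL^{q-1}E+\dots+a_qE=0,\\
\Delta_G\Lambda=0,\qquad \Delta_Ga_1=\dots=\Delta_Ga_q=0 .
\end{gathered}
\end{equation}
We abbreviate the left hand sides by $\cF(u)$. A metric with $\Ric=-\lambda G$ gives the
solution $(G,0,0,\lambda,0)$. The field $W$ is included so that the Bianchi identity imposes
no condition on $E$.

\begin{proposition}\label{formal}
There are a $\Gamma$-invariant open neighborhood $\cU$ of $\cO$ in $\cB$, and a smooth
equivariant family $u_b=(G_b,W_b,E_b,\Lambda_b,a_b)$, $b\in\cU$, of lists of tensors on $\fs$,
with the following properties.
\begin{enumerate}
\item $G_b-G_0\in S^2\fz^*$.
\item If $b(x)\in\cU$ for all $x\in M$, there is a $u$ with value $u_{b(x)}$ at each point
$(x,0)$ such that $\cF(u)=O(r^Q)$.
\item Any two such $u$ agree modulo $O(r^Q)$ after an admissible map is applied to one of them.
\end{enumerate}
\end{proposition}

The proof rests on two lemmas. On $S_b$ let $r$ be the positive character with $Z_0r=r$. A
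left-invariant linear differential operator $\cD$ satisfies $\cD(r^sh)=r^s\cD(s)h$ for
left-invariant $h$. The linear map $\cD(s)$ is its {\em indicial family}. The first lemma
explains the constants in \eqref{L}. Indicial calculations for the operator $\cP$ go back to
\cite{Bi}.

\begin{lemma}\label{indicial}
On $(S_{b_0},G_0)$ let $\cP=\nd^*\nd-2\mathring R$.
\begin{enumerate}
\item $\cL(0)$ annihilates the space $S^2_0\fv^*$ of trace-free horizontal tensors.
\item $\cL(s)$ and $\cP(s)$ are positive definite for $1\le s\le Q-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We identify symmetric tensors with symmetric endomorphisms, and write them in blocks for
$\fs=\fv\oplus\fk$. For $X\in\fv$ define $\iota_X:\fk\to\fv$ by $\iota_XZ_\alpha=J_\alpha X$,
$0\le\alpha\le m-1$. On left-invariant fields Koszul's formula gives $\nd_{Z_0}=0$ and
\begin{equation}\label{koszul}
\nd_X=\begin{pmatrix}0&-\iota_X\\ \iota_X^T&0\end{pmatrix},\qquad
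\nd_{Z_\alpha}=\begin{pmatrix}-J_\alpha&0\\0&\omega_\alpha\end{pmatrix}\quad(\alpha\ge1).
\end{equation}
Here $\omega_\alpha Z_0=-2Z_\alpha$, and $\omega_\alpha Z_\beta=2\delta_{\alpha\beta}Z_0$ for
$\beta\ge1$. For an orthonormal basis $e_a$ we have $\sum\nd_{e_a}e_a=QZ_0$. So the indicial
family of $\nd^*\nd$ is $s(Q-s)+\cC$, where $\cC$ is the symmetric operator with
$$
\langle\cC h,h\rangle=\sum_a\big|[\nd_{e_a},h]\big|^2 .
$$

We first consider $\cK$. Each unit vector $e\in\fs$ lies in a unique $\K$-line, of real dimension
$m$. If $\pi_e$ is the orthogonal projection onto it, then the Jacobi operator of hyperbolic
space is
$$
R(\cdot,e)e=4ee^T-I-3\pi_e .
$$
By \eqref{koszul}, $\fk$ is a line, and the line through $X\in\fv$ is spanned by the $J_\alpha X$.
If $h$ has orthonormal eigenvectors $f_i$ with eigenvalues $h_i$, then
\begin{equation}\label{K}
\cK h=(\tr h)I+3\sum h_i\pi_{f_i}.
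\end{equation}
The symmetries of $R$ give $\langle\pi_ef,f\rangle=\langle\pi_fe,e\rangle$ for unit vectors $e,f$.
Summing over an orthonormal basis of the line through $f$ gives
$\tr(\pi_e\pi_f)=m\langle\pi_fe,e\rangle$. Hence
\begin{equation}\label{Kpos}
\langle\cK h,h\rangle=(\tr h)^2+\frac3m\Big|\sum h_i\pi_{f_i}\Big|^2\ge0 .
\end{equation}

Call a tensor {\em even} if it is block diagonal, and {\em odd} if its diagonal blocks vanish.
The map equal to $-1$ on $\fv$ and $1$ on $\fk$ is an isometric automorphism, so $\cC$ and $\cK$
preserve parity. They also have $I$ as an eigenvector. In what follows, sums over $X$ run over an
orthonormal basis of $\fv$. By \eqref{cliff}, for symmetric $A$,
$$
\sum_X\iota_X\iota_X^T=mI,\qquad \sum_X\iota_X^TA\,\iota_X=(\tr A)I .
$$

Let $h$ be even, with blocks $A$ on $\fv$ and $B$ on $\fk$. The upper right block of $[\nd_X,h]$ is
$A\iota_X-\iota_XB$. Therefore
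\begin{equation}\label{even}
\begin{split}
\langle\cC h,h\rangle={}&2m|A|^2+2d|B|^2-4\tr A\,\tr B\\
&+\sum_{\alpha\ge1}\Big(\big|[J_\alpha,A]\big|^2+\big|[\omega_\alpha,B]\big|^2\Big).
\end{split}
\end{equation}
For $A\in S^2_0\fv^*$, the polarization of \eqref{even} and formula \eqref{K} give
$$
\cC A=4mA-2\sum_{\alpha\ge0}J_\alpha AJ_\alpha^T,\qquad
\cK A=3\sum_{\alpha\ge0}J_\alpha AJ_\alpha^T .
$$
This proves (1).

For (2), note that $\cP=\cL+\frac43\cK+4m-8$. By \eqref{Kpos} it is enough to treat $\cL$. Since
$s(Q-s)\ge Q-1=d+2m-3$, it is enough to show that
\begin{equation}\label{goal}
\cC+\tfrac23\cK>2m+3-d .
\end{equation}
The right hand side is less than $2m$, because $d\ge4$. On multiples of $I$ the left hand side is
$\frac23(d+4m)>2m$. On trace-free even tensors we have $\tr A\,\tr B\le0$, so \eqref{even} gives
$\cC\ge2m$. Thus \eqref{goal} holds on even tensors.

Let $h$ be odd, with block $V:\fk\to\fv$, so that $|h|^2=2|V|^2$. Put $v_\alpha=VZ_\alpha$. The
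diagonal blocks of $[\nd_X,h]$ are $-\iota_XV^T-V\iota_X^T$ and $\iota_X^TV+V^T\iota_X$. By
\eqref{cliff},
$$
\sum_X\tr\big((V^T\iota_X)^2\big)=\sum_{\alpha,\beta\ge0}\langle v_\alpha,J_\beta J_\alpha^Tv_\beta\rangle
=2|V|^2-\Big|\sum_{\alpha\ge0}J_\alpha^Tv_\alpha\Big|^2 .
$$
It follows that
$$
\sum_X\big|[\nd_X,h]\big|^2=2(d+m+4)|V|^2-4\Big|\sum_{\alpha\ge0}J_\alpha^Tv_\alpha\Big|^2
\ge(d-m+4)|h|^2 .
$$
The last step is the Cauchy--Schwarz inequality, and equality holds only if $V=\iota_v$ for some
$v\in\fv$. For $\alpha\ge1$ the map $V\mapsto J_\alpha V+V\omega_\alpha$ is skew, and its eigenvalues
are odd multiples of $i$. So $|[\nd_{Z_\alpha},h]|\ge|h|$. Adding these estimates gives
$$
\langle\cC h,h\rangle\ge(d+3)|h|^2\ge(2m+3-d)|h|^2 ,
$$
and the first inequality is strict unless $V=\iota_v$. In that case $h=-[\nd_v,\pi_{Z_0}]$. The
curvature is parallel, so $\cK$ commutes with $[\nd_v,\cdot\,]$. Also $\cK\pi_{Z_0}=mI+3m\pi_{Z_0}$ by
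\eqref{K}. Hence $\cK h=3mh$, and \eqref{goal} holds in this case too.
\end{proof}

The second lemma provides the boundary values.

\begin{lemma}\label{models}
For $b$ in an invariant neighborhood of $\cO$ there is a left-invariant solution $u_b$ of
\eqref{system} on $S_b$, depending smoothly and equivariantly on $b$, such that
$G_b-G_0\in S^2\fz^*$ and $u_{b_0}=(G_0,0,0,\lambda,0)$.
\end{lemma}
\begin{proof}
Let $G=G_0+\eta$ with $\eta\in S^2\fz^*$ small, and let $b$ be near $\cO$. The operator $\cL(0)$ of
$(S_b,G)$ then has exactly $q$ eigenvalues near zero, counted with multiplicity. Let $\Pi$ be the
spectral projection for these eigenvalues. It is smooth and equivariant in $(b,\eta)$. We solve
\begin{equation}\label{ift}
\Ric(G)+\Lambda G-\delta^*W-\Pi A=0
\end{equation}
for $(\eta,\Lambda,W,A)\in S^2\fz^*\oplus\R\oplus\fk\oplus S^2_0\fv^*$. The element $(-I,I)\in\Gamma$
fixes $b$ and all the unknowns, so the left hand side is even. The space of even tensors has the same
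dimension as the space of unknowns. For $b=b_0$ we have the solution $(0,\lambda,0,0)$.

For $b=b_0$, the Ricci endomorphism of the nilpotent subgroup is $-2\tr(I+\eta)$ on $\fv$ and
$d(I+\eta)$ on $\fz$. Passing to $S_{b_0}$ subtracts $Q\operatorname{ad}Z_0$. So the Ricci endomorphism
of $G$ is
$$
-\lambda\ \text{ on }\R Z_0,\qquad -\lambda+d\,\eta\ \text{ on }\fz,\qquad
-\lambda-2\tr\eta\ \text{ on }\fv .
$$
Write $W=yZ_0+Z$ with $Z\in\fz$. At our solution $\Pi A=A$, by Lemma~\ref{indicial}(1). The linearization
of \eqref{ift} in the unknowns therefore has the components
$$
\dot\Lambda,\qquad -Z,\qquad (\dot\Lambda+2y)I+d\,\eta,\qquad(\dot\Lambda+y-2\tr\eta)I-A
$$
on $Z_0\otimes Z_0$, $Z_0\otimes\fz$, $S^2\fz$ and $S^2\fv$ respectively. If these vanish, then
$\dot\Lambda=0$, $Z=0$, $A=0$ and $\eta=-(2y/d)I$. The last component then gives $y+4(m-1)y/d=0$, so
$y=0$. Hence the linearization is invertible.

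The implicit function theorem now solves \eqref{ift} for $b$ near $\cO$. The solution is equivariant by
local uniqueness. Put $E_b=\Pi A$, and let $z^q+a_1z^{q-1}+\dots+a_q$ be the characteristic polynomial of
$\cL(0)$ on the range of $\Pi$. The second equation of \eqref{system} holds by the Cayley--Hamilton
theorem. The remaining equations hold because $\Lambda$ and the $a_j$ are constant on $S_b$.
\end{proof}

\noindent
{\em Proof of Proposition~\ref{formal}.}
Take $u_b$ from Lemma~\ref{models}. By equivariance, $x\mapsto u_{b(x)}$ is a well defined smooth boundary
value. Let $u$ be any extension of it. For every function $f$ we have
$$
e_a(r^sf)=s\,\delta_{a0}\,r^sf+O(r^{s+1}).
$$
The components of $\cF(u)$ are universal smooth expressions in the components of $u$, the structure
functions, and their derivatives along the $e_a$. Taking $s=0$, we see that the value of $\cF(u)$ at
$(x,0)$ is that of $\cF(u_{b(x)})$ on $S_{b(x)}$. So $\cF(u)=O(r)$. In the same way, for $s\ge1$,
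\begin{equation}\label{perturb}
\begin{aligned}
\cF(u+r^sv)&=\cF(u)+r^sI_b(s)v+O(r^{s+1}),\\
\exp(\Lie_{r^s\zeta})u&=u+r^s\gamma_b(s)\zeta+O(r^{s+1}),
\end{aligned}
\end{equation}
where $b=b(x)$. Here $I_b(s)$ and $\gamma_b(s)$ are the indicial families on $S_b$ of the linearization of
$\cF$ at $u_b$ and of $\zeta\mapsto\Lie_\zeta u_b$. Since $\cF$ commutes with admissible maps and
$\cF(u)=O(r)$, we have $I_b(s)\gamma_b(s)=0$.

We claim that for $b$ near $\cO$ and $s=1,\dots,Q-1$, the map $I_b(s)$ is surjective and $\gamma_b(s)$ is an
isomorphism onto its kernel.

First, $\gamma_b(s)$ is injective. Indeed, write $\zeta=tZ_0+\zeta'$ with $\zeta'\in\fv\oplus\fz$. The
metric component of $\gamma_b(s)\zeta$ takes the value $2st$ on $(Z_0,Z_0)$. For $\xi\in\fv\oplus\fz$ it takes
the value $G_b(s\zeta'+[Z_0,\zeta'],\xi)$ on $(Z_0,\xi)$. These values determine $\zeta$.

Next, by \cite[Theorem 1.174]{Be}, the linearization of $\cF$ at $u_{b_0}$ sends
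$(h,\dot W,\dot E,\dot\Lambda,\dot a)$ to
$$
\Big(\tfrac12\cP h-\delta^*(\beta h+\dot W)+\dot\Lambda G_0-\dot E,\ \ \cL^q\dot E,\ \
\Delta_{G_0}\dot\Lambda,\ \ \Delta_{G_0}\dot a\Big),
$$
where $\beta h$ is the vector field dual to $-\operatorname{div}h+\frac12d\tr h$. The indicial family of
$\Delta_{G_0}$ is $s(Q-s)\ne0$, and those of $\cL^q$ and $\cP$ are invertible by Lemma~\ref{indicial}(2). So we
can solve first for $\dot a$, $\dot\Lambda$ and $\dot E$, and then for $h$, taking $\dot W=-\beta(s)h$. Thus
$I_{b_0}(s)$ is surjective. Surjectivity persists on an invariant neighborhood $\cU$ of $\cO$. The number of
unknowns exceeds the number of equations by $\dim\fs$, so the kernel has dimension $\dim\fs$. This proves the
claim.

Suppose that $\cF(u)=O(r^s)$ with $1\le s\le Q-1$. Surjectivity and \eqref{perturb} give a smooth $v$ with
$\cF(u+r^sv)=O(r^{s+1})$. This proves (2) by induction. Suppose that $u$ and $u'$ are as in (2), and that
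$u'=u+r^sv$ with $1\le s\le Q-1$. Then $I_b(s)v=0$ at $r=0$, so $v=\gamma_b(s)\zeta$ there for a smooth
$\zeta$. The list $\exp(\Lie_{r^s\zeta})u$ is again as in (2), and it agrees with $u'$ modulo $O(r^{s+1})$. This
proves (3) by induction.
\qed

\section{Invariant Operators Via Poincar\'e Metrics}\label{ops}

We now apply the obstruction construction of \cite{GJMS}, \cite{GZ} and \cite{GG} to the metric just obtained.
For the moment we keep the assumptions on the type made in Section~\ref{poincare}.

\begin{proposition}\label{near}
Let $1\le k\le Q/2$. On the open set where $b(x)\in\cU$ there is a natural conformally invariant differential
operator $P':\E(k-Q/2)\to\E(-k-Q/2)$ whose principal symbol is that of $\Delta_g^k$.
\end{proposition}
\begin{proof}
Let $G$ be the metric of Proposition~\ref{formal}(2), and put $\nu=Q/2-k$, a nonnegative integer. We have
$$
\Delta_G=-\sum G^{ab}(e_ae_b-\nd_{e_a}e_b).
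$$
At $r=0$ the fields $e_0,e_i$ are orthonormal and orthogonal to the $e_\alpha$. Also
$\sum G^{ab}\nd_{e_a}e_b=Qe_0$ there, since its inner product with $\zeta\in\fs$ is
$\tr\operatorname{ad}\zeta$. It follows that
\begin{equation}\label{expand}
r^{-\nu}\circ\big(\Delta_G-\nu(Q-\nu)\big)\circ r^\nu=e_0(2k-e_0)+\sum_{j\ge1}r^j\cD_j .
\end{equation}
Each $\cD_j$ is a polynomial in $e_0$ whose coefficients are differential operators on $M$ of order at most two.
The operator $\cD_1$ involves no derivatives along $M$, and the part of $\cD_2$ of second order along $M$ is
$-\sum X_i^2$.

Let $f\in C^\infty(M)$, and apply \eqref{expand} to $F=\sum r^jF_j$ with $F_0=f$. The coefficient of $r^j$ in the
result is $j(2k-j)F_j$ plus terms involving $F_0,\dots,F_{j-1}$. So there is an $F$, unique modulo $O(r^{2k})$,
such that
\begin{equation}\label{obstruction}
\big(\Delta_G-\nu(Q-\nu)\big)(r^\nu F)=r^{Q-\nu}\psi+O(r^{Q-\nu+1})
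\end{equation}
for some $\psi\in C^\infty(M)$. The function $\psi$ does not depend on the ambiguity in $F$.

By induction, $F_j$ is given by a differential operator of order at most $j$ applied to $f$, for $j<2k$. Only the
second order part of $\cD_2$ contributes to the top order. Thus, modulo operators of lower order,
$$
2i(2k-2i)F_{2i}=-\Delta_gF_{2i-2}\quad(1\le i<k),\qquad \psi=\Delta_gF_{2k-2}.
$$
Hence $P'f=(-4)^{k-1}((k-1)!)^2\,\psi$ has the principal symbol of $\Delta_g^k$.

We check that $P'$ does not depend on the choice of $G$, using Proposition~\ref{formal}(3). An admissible map
carries \eqref{obstruction} to the same equation for the transformed metric, and it changes neither $f$ nor
$\psi$. A change of $G$ by $O(r^Q)$ changes the left hand side by $O(r^{Q+\nu})$, which is harmless if $\nu>0$. If
$\nu=0$ the change is $O(r^{Q+1})$, because $\Delta_G$ has no term of order zero and $e_aF=O(r)$. So $P'$ is well
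defined and natural.

Finally, the same $G$ may be used for $g$ and for $\hat g=e^{2\Up}g$. Rewriting \eqref{obstruction} in terms of
$\hat r=e^\Up r$ gives $\hat f=e^{-\nu\Up}f$ and $\hat\psi=e^{-(Q-\nu)\Up}\psi$. This is the asserted invariance.
\end{proof}

\noindent
{\em Proof of Theorem~\ref{main}.}
It suffices to find a natural conformally invariant operator with the right principal symbol. We can then take its
real part, and average that with its formal adjoint.

If the type admits no Iwasawa points, we use Theorem~\ref{generic}. For type $(n)$ the result is that of \cite{GJMS}.
In the remaining cases $Q$ is even.

For type $(2,1)$ we have $Q=4$ and $k\le2$. A local orientation of $H$ makes the conformal class into a CR structure.
The metric $g$ determines the contact form $\theta$ whose Levi metric is $g$, and $\hat\theta=e^{2\Up}\theta$. So the
CR densities of weight $(w,w)$ are our $\E(2w)$. For $2w=k-2$ and $k\le 2$, \cite[Theorem 1.1]{GG} gives a natural CR
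invariant operator from weight $(w,w)$ to weight $(w-k,w-k)$, whose principal symbol is a nonzero constant multiple of
that of $\Delta_g^k$. We normalize it and average over the two local orientations.

There remain the types considered in Section~\ref{poincare}. Fix a smooth $\Gamma$-invariant function $\chi$ on $\cB$
which is compactly supported in $\cU$ and equal to $1$ near $\cO$. Then $\chi(b(x))$ is a natural, conformally
invariant function on $M$. Let $P'$ be the operator of Proposition~\ref{near}, and let $P''$ be that of
Theorem~\ref{generic} with $w=k-Q/2$. The supports of $\chi(b)$ and $1-\chi(b)$ lie in the open sets on which $P'$ and
$P''$ respectively are defined. Therefore
$$
\chi(b)P'+(1-\chi(b))P''
$$
is a natural conformally invariant operator on all of $M$, with the principal symbol of $\Delta_g^k$.
\qed

\medskip
We end with the Yamabe problem. The difference $S_g=P_2-\Delta_g$ is real, formally self-adjoint and of order at most
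one, so it is a function. On a Carnot group it is constant by naturality, and then zero by invariance under dilations.
For $\hat g=u^{4/(Q-2)}g$, conformal invariance gives
$$
\Delta_gu+S_gu=S_{\hat g}\,u^{2^*-1}.
$$
Thus the critical equation $\Delta u=u^{2^*-1}$ on an arbitrary Carnot group is an equation of constant scalar curvature.

The proof below is the usual subcritical argument (see \cite{LP} and \cite{JL}). It uses the following standard facts
about sub-Laplacians on closed equiregular manifolds. The horizontal Sobolev space embeds in $L^{2^*}$, and compactly in
$L^p$ for $p<2^*$. Moser iteration, the Harnack inequality and scale-invariant H\"older estimates hold on small
Carnot--Carath\'eodory balls \cite{CDG}. Higher regularity follows from \cite{RS}.

\medskip
\noindent
{\em Proof of Theorem~\ref{yamabe}.}
Let $\phi_x$ be the charts constructed in Lemma~\ref{charts}. Let $\phi_{x,\epsilon}$ be the dilation of $\fn_x$ by
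$\epsilon$ followed by $\phi_x$. As $\epsilon\to0$, the fields $\epsilon\,\phi_{x,\epsilon}^*X_i$ converge to the
$\tilde v_i$, and $\epsilon^{-Q}\phi_{x,\epsilon}^*\mu_g$ converges to the Popp measure of $N_x$. The convergence is smooth
on compact sets and locally uniform in $x$. Transplanting a compactly supported test function by $\phi_{x,\epsilon}$ gives
$Y(M)\le Y_x$.

For $2<p<2^*$, let $y_p$ be the infimum of $\int uP_2u\,d\mu_g$ subject to $\|u\|_p=1$. By compactness it is attained by some
$u_p\ge0$. This function is bounded, positive and smooth, and $P_2u_p=y_pu_p^{p-1}$. The $y_p$ are bounded below by
H\"older's inequality, and $\limsup_{p\to2^*}y_p\le Y(M)$. Choose a sequence $p\to2^*$ along which $y_p\to y\le Y(M)$.

Suppose first that the $u_p$ are uniformly bounded. Then a subsequence converges uniformly to a function $u\ge0$ with
$\|u\|_{2^*}=1$ and $P_2u=yu^{2^*-1}$. It follows that $y=Y(M)$, that $u$ is a smooth positive minimizer, and that
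$u^{4/(Q-2)}g$ has constant scalar curvature.

Otherwise we may assume that $m_p=\max u_p=u_p(x_p)\to\infty$ and $x_p\to x$. Put $\epsilon_p=m_p^{1-p/2}$ and
$v_p=m_p^{-1}u_p\circ\phi_{x_p,\epsilon_p}$. By the H\"older estimates a subsequence converges locally uniformly to a function
$v$ on $N_x$ with
$$
0\le v\le1,\qquad v(0)=1,\qquad\Delta v=yv^{2^*-1}.
$$
Since $\epsilon_p^{-Q}m_p^{-p}=m_p^{p(Q-2)/2-Q}\le1$, we have $\|v\|_{2^*}\le1$. For a cutoff function $\eta$,
$$
Y_x\|\eta v\|_{2^*}^2\le\int|d_H(\eta v)|^2=y\int\eta^2v^{2^*}+\int|d_H\eta|^2v^2 .
$$
Let $\eta$ run through expanding dilates of a fixed cutoff equal to $1$ near the origin. The last term tends to zero by
H\"older's inequality. Hence $Y_x\le y\|v\|_{2^*}^{2^*-2}$. As $Y_x>0$, this gives $Y_x\le y\le Y(M)$, contrary to the
hypothesis.
\qed

\end{document}
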